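\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}

\title{Linear-Size Sparsifiers of Monotone Decomposable\\ Submodular Functions in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rafiey and Yoshida showed that a sum of $N$ monotone submodular functions on $n$ elements can be approximated, in polynomial time, by a weighted sum whose number of terms does not depend on $N$. Later work reduced this number to $n/\epsilon^2$ times logarithmic factors in $n$, which independent sampling cannot avoid. We remove these factors. Our main result is a randomized polynomial-time algorithm that, using only value oracles, finds a $(1\pm\epsilon)$-approximation with $O(n\epsilon^{-2}\log(2/\epsilon))$ terms. This is optimal in $n$, and optimal in $\epsilon$ up to the logarithm. We also show that a sum of arbitrary integer-valued submodular functions can be minimized exactly with $O(n)$ queries per term when $N$ is at least a fixed power of $n$ and the values are polynomial in $N$. This too is optimal.
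\end{abstract}

\section{Introduction}
A function $f\colon 2^E\to\bbR$ on a ground set of $n$ elements is \emph{submodular} if
\[
f(S)+f(T)\ge f(S\cup T)+f(S\cap T)\qquad\forall S,T\subseteq E,
\]
and \emph{monotone} if $f(S)\le f(T)$ whenever $S\subseteq T$. Objectives that come from data are usually \emph{decomposable}: they have the form $F=\sum_{i=1}^N f_i$, with one submodular term for each client, agent or data point. Typically $N$ is far larger than $n$. Rafiey and Yoshida~\cite{RY22} proposed replacing $F$ by a \emph{sparsifier}, a weighted sum of a few of the $f_i$ that is within a factor $1\pm\epsilon$ of $F$ on every set.

\begin{example}[Representative committees]
Suppose that agent $i$ values a set $S$ of public projects at $f_i(S)$, where $f_i$ is monotone and submodular. A sparsifier is a weighted committee whose valuation of every set of projects is close to that of the whole population. We would like to find a committee of size proportional to the number of projects, by asking agents only for their values of particular sets.
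\end{example}

For monotone terms, polynomial-time algorithms are known that keep $\widetilde O(n/\epsilon^2)$ terms~\cite{JLLS23,KPS24}. They are based on independent sampling, which needs $\Omega(n\log n)$ terms even for modular functions, by the coupon collector bound. Two methods get past this bound in other settings. The method of Batson, Spielman and Srivastava~\cite{BSS12} is efficient, but it relies on eigenvalues to certify the approximation. The recent method of Reis and Rothvoss~\cite{RR26} for $\ell_1$ norms needs no such certificate, but it takes exponential time. The obstacle is that it has to find a query on which a candidate reweighting fails. For submodular functions this means maximizing a difference of two submodular functions, which is NP-hard. We obtain linear size without solving that problem.

\subsection{Our contributions}
\paragraph{Monotone functions.} All functions are given by value oracles with rational values. We suppress polynomial factors in the bit length of these values.

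\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_N\colon2^E\to\bbR_+$ be monotone submodular functions with sum $F$, and let $\epsilon\in(0,1)$. There is a randomized algorithm, running in time $O(Nn)+\poly(n/\epsilon)$, that with probability at least $1-1/(10n)$ outputs $\bm w\in\bbR^N_+$ with
\[
O\Big(\frac{n}{\epsilon^2}\log\frac2\epsilon\Big)
\]
non-zero entries such that $F'=\sum_i w_if_i$ satisfies $|F'(S)-F(S)|\le\epsilon F(S)$ for all $S\subseteq E$.
\end{theorem}

\begin{remark}[Tightness]\label{rem:tight}
For $n^{-1/2}\le\epsilon\le1/100$, some coverage functions need $\Omega(n/\epsilon^2)$ terms. This is the analogue of the lower bound for graph cuts~\cite{ACK16}; a short proof is in Section~\ref{sec:tight}.
\end{remark}

\paragraph{Non-monotone functions and minimization.} Theorem~\ref{thm:main} also gives linear-size sparsifiers with additive error for arbitrary submodular hypergraphs (Corollary~\ref{cor:additive}). A second goal of~\cite{RY22} was to speed up minimization, where a sparsifier yields only an approximate answer. A separate and much simpler sampling argument yields the exact one.

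\begin{theorem}\label{thm:min}
Let $f_1,\dots,f_N\colon 2^E\to\bbZ\cap[-M,M]$ be submodular, and let $\beta\ge2$. A randomized algorithm finds a minimizer of $\sum_if_i$ with probability at least $9/10$ in $r=O(1+\log_\beta(NM))$ rounds. Each round takes time polynomial in $N,n,\beta$ and $\log M$, and makes $O(Nn)+\beta^2n^{O(1)}\log(2r)$ queries. In particular, for an absolute constant $C$, if $N\ge n^C$ and $M\le N^{O(1)}$ then $O(Nn)$ queries suffice. For $n\ge2$ and $M\ge n^2$, every randomized algorithm needs $\Omega(Nn)$ queries.
\end{theorem}

\paragraph{Techniques.} As in~\cite{RR20,RR26}, we repeatedly multiply the weights by $1+s_i$, where $\bm s$ is a partial coloring. We show that for every $S$ the vector $(f_i(S))_i$ is close to a sum of vectors attached to \emph{pieces} of $S$. A piece is grown from one element until it overlaps the rest of $S$ no more than it overlaps a sparse random set. The main point is that this growth can be imitated by a random process that does not know $S$, at a bounded loss in probability per element. Thus the $2^n$ conditions on $\bm s$ reduce to $n$ conditions, one for each starting element, each about an average over a fixed distribution. We enforce them on pieces of logarithmic size by sampling. On larger pieces they hold automatically, because our $\bm s$ is a Lipschitz function of a Gaussian vector.

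\subsection{Related work}
The polynomial-time algorithm of~\cite{RY22} keeps $O(Bn^{2.5}\log n/\epsilon^2)$ monotone terms, where $B$ bounds the number of vertices of their base polytopes. Kudla and \v{Z}ivn\'y~\cite{KZ23} improved this for functions of low curvature. Kenneth and Krauthgamer~\cite{KK24} obtained $O(n^2/\epsilon^2)$. Jambulapati, Lee, Liu and Sidford~\cite{JLLS23} obtained $\widetilde O(n/\epsilon^2)$ for symmetric functions, and Khanna, Putterman and Sudan~\cite{KPS24} reduced the monotone case to the symmetric one. For general non-negative terms, Bao, Cai, Chen, He and Zhang~\cite{BCCHZ26} recently obtained $O(n^2\log n/\epsilon^2)$. There $\Omega(n^2)$ terms are necessary, so Theorem~\ref{thm:main} fails if monotonicity is simply dropped.

For exact minimization, the best published bound that we know for terms of full support is $\widetilde O(Nn^2)$ queries. It follows by applying~\cite{LSW15} to the sum, or from the decomposable method of Dong, Jiang, Lee, Padmanabhan and Ye~\cite{DJLPY22}.

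Several ingredients of our proof come from earlier work. Importance scores based on the principal partition appear in~\cite{BCCHZ26}; see also~\cite{Qua24}. Growing a set until its boundary is small goes back at least to Leighton and Rao~\cite{LR99}, and Bilu and Linial~\cite{BL06} used connected sets of logarithmic size to control the discrepancy of a signing. Inequality~\eqref{eq:downset} is a form of the comparison between spread and product measures due to Li~\cite{Li26} and, for thinned sets, to Fang and Wang~\cite{FW26}. We prove the form we need and claim no novelty for it. To make it algorithmic we use the Fourier search of Goldreich--Levin and Kushilevitz--Mansour~\cite{GL89,KM93}.

\section{Preliminaries}
For a vector $\bm x$ and a set $S$ of indices, $x(S)=\sum_{v\in S}x_v$. A \emph{sub-distribution} is a non-negative measure of total mass at most one. Sampling from it aborts with the remaining probability.

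\begin{definition}[$\epsilon$-sparsifier]
A vector $\bm w\ge\bm 0$ is an \emph{$\epsilon$-sparsifier} of $F=\sum_if_i$ if $|\sum_iw_if_i(S)-F(S)|\le\epsilon F(S)$ for all $S$. Its \emph{size} is its number of non-zero entries.
\end{definition}

\paragraph{Submodular functions.} We call $f$ \emph{normalized} if $f(\emptyset)=0$, and write $f(T\mid B)=f(T\cup B)-f(B)$. If $f$ is monotone and submodular, then $f(\cdot\mid B)$ is monotone, submodular and subadditive, and
\begin{equation}\label{eq:cond}
0\le f(T\mid B)-f(T\mid B')\le f(B')-f(B)\qquad\text{for }B\subseteq B'.
\end{equation}
A submodular function on a lattice of sets has a least and a greatest minimizer, and both can be found in strongly polynomial time~\cite{GLS88}.

\begin{theorem}[Fujishige~\cite{Fuj80}]\label{thm:base}
For a normalized monotone submodular $F$, one can compute in polynomial time a vector $\bm p\ge\bm 0$, the minimum-norm base, such that $p(S)\le F(S)$ for all $S$, with equality for every set of the form $\{v:p_v\le\lambda\}$.
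\end{theorem}

\paragraph{Concentration bounds.} We use Hoeffding's inequality. By the median-of-means estimator, the mean of a variable with second moment at most $H^2$ can be estimated within $\zeta$, with failure probability $\delta$, from $O((1+H^2/\zeta^2)\log(1/\delta))$ samples. If $\bm z$ is a standard Gaussian vector and $\psi$ is odd and $1$-Lipschitz, then $\bbP[|\psi(\bm z)|>t]\le2e^{-t^2/2}$.

\begin{theorem}[Royen~\cite{Roy14}]\label{thm:gci}
The Gaussian measure of an intersection of closed symmetric convex sets is at least the product of their Gaussian measures.
\end{theorem}

\begin{theorem}[Rothvoss~\cite{Rot17}]\label{thm:rot}
There is a constant $\kappa>0$ with the following property. Let $\mc K\subseteq\bbR^d$ be a closed symmetric convex set of Gaussian measure at least $e^{-\kappa d}$, and let $\bm z$ be a standard Gaussian vector. With probability $1-e^{-\Omega(d)}$, the point of $\mc K\cap[-1,1]^d$ nearest to $\bm z$ has at least $\kappa d$ coordinates in $\{-1,1\}$.
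\end{theorem}

\section{Constructing a sparsifier}
Our goal in this section is the following step, which removes a constant fraction of the terms. We write $\bm f(S)=(f_1(S),\dots,f_m(S))$.

\begin{theorem}\label{thm:step}
There are constants $c_0,C_0>0$ and a randomized algorithm with the following guarantee. Given $m\ge C_0n$ normalized monotone submodular functions with sum $F$, it runs in time $\poly(m)$. With probability $1-O(1/m)$ it outputs $\bm s\in[-1,1]^m$ with at least $c_0m$ entries equal to $-1$ and
\[
|\ip{\bm s,\bm f(S)}|\le C_0\sqrt{\frac nm\log\frac mn}\;F(S)\qquad\forall S\subseteq E.
\]
\end{theorem}

Put $K=\lceil\sqrt{m/n}\,\rceil\ge2$ and $\gamma=1/K$. Let $\bm p$ be as in Theorem~\ref{thm:base}. The elements with $p_v=0$ form a set of value zero, so they affect no $f_i$ and we ignore them. For the others, let
\[
k_v=\lceil\log_4p_v\rceil,\qquad A_l=\{v:k_v\le l\}\quad(l\in\bbZ).
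\]
Then $F(A_l)=p(A_l)$. We call $l$ the \emph{scale}.

\paragraph{Tokens.} A \emph{token of scale $l$} is a pair $a=(v,j)$ with $l<k_v\le j\le k_v+n$. Its \emph{depth} is $d=j-l\ge1$. We attach four numbers to it:
\[
\alpha_a=4^{j+1},\qquad \eta_a=\gamma2^{-d},\qquad \xi_a=\alpha_a/\eta_a,\qquad c_a=9\ln(1/\eta_a).
\]
Here $\alpha_a$ will be the penalty for discarding the token, $\eta_a$ a deletion probability, $\xi_a$ the amount of $F$ that the token can pay for, and $c_a$ its description length. We have
\begin{equation}\label{eq:token}
c_a\ge12,\qquad \alpha_a\le4^l\eta_a^{-2},\qquad \sum_{l<k_v}\sum_{j\ge k_v}2^{-(j-l)}=2\quad\text{for each }v.
\end{equation}
Where a set of elements is expected, a set of tokens stands for the set of its elements.

For a set $X$ of tokens of scale $l$, let $J_l(X)$ be the greatest minimizer of the submodular function $\psi(Z)=F(Z\mid A_l)-\xi(Z)$ over $Z\subseteq X$. Then
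\begin{equation}\label{eq:J}
F(J_l(X)\mid A_l)\le\xi(X),\qquad J_l(J_l(X))=J_l(X),\qquad X\subseteq X'\Rightarrow J_l(X)\subseteq J_l(X').
\end{equation}
The first two statements are immediate. For the third, let $Z=J_l(X)$ and $Z'=J_l(X')$. Then $\psi(Z\cup Z')\le\psi(Z')+\psi(Z)-\psi(Z\cap Z')\le\psi(Z')$, so $Z\subseteq Z'$.

We use two kinds of random token sets. The \emph{noise} $X_l$ contains each token $a$ of scale $l$ independently with probability $\eta_a^8$. The \emph{thinning} $R^\circ$ of a token set $R$ is obtained by deleting each $a\in R$ independently with probability $\eta_a$.

\paragraph{Backgrounds and importance.} Let $X_{l,t}$, for $l\in\bbZ$ and $1\le t\le2K$, be independent copies of the noises. For $0\le\theta\le K$ define
\[
W_l(\theta)=A_l\cup\bigcup\big\{J_{l'}(X_{l',t}):\ l'\le l,\ t\le\min\{2K,(l-l')K+\theta\}\big\}.
\]
These sets form a chain: $W_l(0)\subseteq\dots\subseteq W_l(K)\subseteq W_{l+1}(0)$. The \emph{backgrounds} are the sets $W_l=W_l(\theta)$ for a single uniformly random $\theta\in\{0,\dots,K-1\}$. Noises and thinnings used below are independent of the backgrounds. By~\eqref{eq:token}, almost surely only finitely many $X_{l,t}$ are non-empty. So $W_l$ is empty for all small enough $l$, and equals $E$ for all large enough $l$. The \emph{importance} of $f_i$ is
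\[
\tau_i=\sum_{l\in\bbZ}4^{-l}\,\E f_i(W_{l+1}).
\]

\begin{lemma}\label{lem:tau}
The variable $Y=\sum_l4^{-l}F(W_{l+1})$ satisfies $\sum_i\tau_i=\E Y\le8n$ and $\E Y^2=O(n^2)$.
\end{lemma}
\begin{proof}
By submodularity and~\eqref{eq:J}, $F(W_{l+1})\le p(A_{l+1})+\sum_{l'\le l+1}\sum_t\xi(X_{l',t})$. Summing the geometric series gives $Y\le6n+6Y'$, where $Y'=\sum_{l,t}4^{-l}\xi(X_{l,t})$. This is a sum of independent terms, $2K$ for each token $a$ of each scale. Each such term is at most $\eta_a^{-3}$ and is non-zero with probability $\eta_a^8$. By~\eqref{eq:token}, $Y'$ has mean at most $2K\sum_a\eta_a^5\le4\gamma^4n\le n/4$ and variance at most $2K\sum_a\eta_a^2\le2n$.
\end{proof}

\paragraph{Pieces.} A \emph{piece} is a non-empty set $T$ of tokens of one scale $l$; the scale is regarded as part of the piece. Define
\begin{align*}
\Phi_l(T\mid Z)&=F(T\mid W_l\cup Z)+F(T\mid W_{l+1}\cup Z),\\
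h_T(X)&=\min_{T'\subseteq T}\big\{\Phi_l(T'\mid J_l(X))+\alpha(T\setminus T')\big\}.
\end{align*}
For fixed backgrounds, $h_T$ is a non-increasing function of the token set $X$, with values in $[0,\alpha(T)]$. It can be evaluated by two submodular minimizations. Let $T^*$ be the greatest minimizer when $X=X_l$, let $J=J_l(X_l)$, and define
\[
\bm u(T)=\E\big[\bm f(T^*\mid W_l\cup J)-\bm f(T^*\mid W_{l+1}\cup J)\big].
\]
By~\eqref{eq:cond},
\begin{equation}\label{eq:flat}
0\le u_i(T)\le\E f_i(W_{l+1})\le4^l\tau_i .
\end{equation}

\begin{definition}
Let $R$ be a set of tokens of scale $l$. A piece $T\subseteq R$ is \emph{closed in $R$} if
\[
\E h_T(X_l)\le\E h_T\big((R\setminus T)^\circ\big)+\gamma4^l.
\]
A \emph{peeling} of $R$ is an ordered partition $(T_1,\dots,T_r)$ of $R$ in which each $T_t$ is closed in $T_t\cup\dots\cup T_r$.
\end{definition}

Informally, $T$ is closed if the rest of $R$ lowers its marginal value no more than noise does. The next lemma says that the pieces of a peeling contribute almost additively.

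\begin{lemma}\label{lem:decomp}
For every $S\subseteq E$ there are sets $R_l$ of tokens of scale $l$, for $l\in\bbZ$, with
\[
\sum_l4^l|R_l|\le2F(S),\qquad\sum_l4^lc(R_l)=O(\log K)\,F(S),
\]
such that the following holds. If $\mc P$ is the family of all pieces in any peelings of the sets $R_l$, then
\[
\Big\|\bm f(S)-\sum_{T\in\mc P}\bm u(T)\Big\|_1\le40\gamma F(S).
\]
\end{lemma}
\begin{proof}
Order $S$ arbitrarily, and let $b_v$ be the marginal value of $v$ under $F$ given its predecessors. Then $b(S)=F(S)$, and for all $D\subseteq S$ and $B\subseteq E$,
\begin{equation}\label{eq:drop}
F(S\mid B)-F(S\setminus D\mid B)\le b(D).
\end{equation}
Let $j_v$ be the least $j\ge k_v$ with $4^j\ge b_v$. Since $b_v\le F(A_{k_v})\le n4^{k_v}$, we have $j_v\le k_v+n$. Also $\sum_{v\in S}4^{k_v}\le4p(S)\le4F(S)$ and $\sum_{v\in S}4^{j_v}\le8F(S)$. Put
\[
R_l=\{(v,j_v):v\in S\setminus A_l\}.
\]
The first two bounds follow by summing geometric series, since $c_a=O(\log K+d)$ for a token of depth $d$.

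\emph{Step 1: one more copy of the noise changes little.} Let
\[
\delta_l=\E\big[F(S\mid W_l(\theta))-F(S\mid W_l(\theta+1))\big].
\]
Averaging over $\theta$ and telescoping along the chain gives $\sum_l\delta_l\le\gamma F(S)$. The set $W_l(\theta+1)$ contains $W_l(\theta)$ and $J_l(X_{l,\theta+1})$, which are independent given $\theta$. The same holds for $W_{l+1}(\theta+1)$, with $W_{l+1}(\theta)$ and $J_l(X_{l,K+\theta+1})$. Hence, for $J=J_l(X_l)$,
\begin{equation}\label{eq:dial}
\E\big[\Phi_l(S\mid\emptyset)-\Phi_l(S\mid J)\big]\le\delta_l+\delta_{l+1}.
\end{equation}

\emph{Step 2: an upper bound on the total value of the pieces.} Fix $l$, a peeling $(T_1,\dots,T_r)$ of $R_l$, and one thinning $R_l^\circ$. Let
\[
U_t=R_l^\circ\cap(T_{t+1}\cup\dots\cup T_r),\qquad Z_t=J_l(U_t),\qquad T_t'=T_t\cap Z_{t-1}.
\]
By~\eqref{eq:J} the sets $Z_t$ decrease, so $Z_t$ contains $T'_{t+1},\dots,T'_r$. Therefore $\sum_t\Phi_l(T'_t\mid Z_t)\le\Phi_l(\bigcup_tT_t'\mid\emptyset)\le\Phi_l(S\mid\emptyset)$. Using $T_t'$ in the definition of $h_{T_t}$, we get
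\begin{equation}\label{eq:upper}
\sum_th_{T_t}(U_t)\le\Phi_l(S\mid\emptyset)+\alpha(R_l\setminus R_l^\circ)+\alpha(L_l),\qquad L_l:=R_l^\circ\setminus\bigcup_tT'_t .
\end{equation}
The deleted tokens satisfy $\sum_l\E\,\alpha(R_l\setminus R_l^\circ)\le\gamma\sum_{v\in S}4^{j_v+1}\le32\gamma F(S)$.

To bound $\alpha(L_l)$, we first show that $Z:=J_l(L_l)$ is empty. Otherwise take the least $t$ for which $Z$ meets $T_t$. Then $Z\subseteq U_{t-1}$, so $Z=J_l(Z)\subseteq Z_{t-1}$. This gives $Z\cap T_t\subseteq T'_t$, contradicting $Z\subseteq L_l$. Hence $\xi(D)\le F(D\mid A_l)$ for every $D\subseteq L_l$. Apply this to the tokens of $L_l$ with $k_v=l+d$, which satisfy $\alpha_a\le\gamma2^{-d}\xi_a$. We obtain
\[
\alpha(L_l)\le\sum_{d\ge1}\gamma2^{-d}F(S\cap A_{l+d}\mid A_l)\le\sum_{d\ge1}\gamma2^{-d}\big(F(S\mid A_l)-F(S\mid A_{l+d})\big).
\]
The sum of the right side over $l$ is $\gamma F(S)\sum_dd2^{-d}=2\gamma F(S)$.

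The tolerances in the definition of a closed piece add up to at most $\gamma\sum_l4^l|R_l|\le2\gamma F(S)$. So closedness, \eqref{eq:upper} and~\eqref{eq:dial} give
\begin{equation}\label{eq:gap}
\E\Big[\sum_th_{T_t}(X_l)-\Phi_l(S\mid J)\Big]\le e_l,\qquad\text{where }\sum_le_l\le38\gamma F(S).
\end{equation}

\emph{Step 3: from total values to vectors.} Fix the backgrounds and $X_l$. Let $S^*=\bigcup_tT_t^*$ and $D=R_l\setminus S^*$. For each of the two sets $B=W_l\cup J$ and $B=W_{l+1}\cup J$, the vectors
\[
\bm y_B=\sum_t\bm f(T_t^*\mid B)-\bm f(S^*\mid B),\qquad\bm y'_B=\bm f(S\mid B)-\bm f(S^*\mid B)
\]
are non-negative, by subadditivity and monotonicity. Since $A_l\subseteq B$, \eqref{eq:drop} gives $\|\bm y_B'\|_1\le b(D)\le\alpha(D)/4$. Consequently
\[
\sum_th_{T_t}(X_l)-\Phi_l(S\mid J)=\alpha(D)+\sum_B\big(\|\bm y_B\|_1-\|\bm y'_B\|_1\big)\ge\sum_B\|\bm y_B-\bm y'_B\|_1 .
\]
Note that $\bm y_B-\bm y_B'=\sum_t\bm f(T_t^*\mid B)-\bm f(S\mid B)$. Taking expectations and using~\eqref{eq:gap}, we see that $\sum_t\bm u(T_t)$ is within $\ell_1$ distance $e_l$ of $\E[\bm f(S\mid W_l\cup J)-\bm f(S\mid W_{l+1}\cup J)]$. By~\eqref{eq:cond} and~\eqref{eq:dial}, that vector is within $\delta_l+\delta_{l+1}$ of $\E[\bm f(S\mid W_l)-\bm f(S\mid W_{l+1})]$. The last vectors are non-negative and their sum over $l$ is $\bm f(S)$. The total error is at most $40\gamma F(S)$.
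\end{proof}

\paragraph{Guessing closed pieces.} Call a piece $T$ \emph{small} if $c(T)<\ln m$, and \emph{large} otherwise. We next construct distributions that produce closed pieces of every token set $R$ without depending on $R$.

\begin{lemma}\label{lem:pi}
For each $v\in E$ there is a sub-distribution $\pi_v$ on pieces with the following properties.
\begin{enumerate}
\item[(i)] If $R$ is a set of tokens of one scale that contains a token of $v$, then
\[
\sum_{T\text{ closed in }R}\pi_v(T)\,e^{6c(T)}\ge1.
\]
\item[(ii)] Given samples of the backgrounds, the restriction of $\pi_v$ to small pieces can be sampled in time $\poly(m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A single growth step is provided by the following claim, proved in Section~\ref{sec:claim}.
\begin{claim}\label{claim:grow}
For each piece $T$ there is a sub-distribution $Q_T$ on non-empty token sets of the same scale such that, whenever $T\subseteq R$ is not closed in $R$,
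\[
\sum_{U\subseteq R\setminus T}Q_T(U)\,e^{5c(U)}\ge1.
\]
If $T$ is small, then the restriction of $Q_T$ to sets with $c(U)<\ln m$ can be sampled in time $\poly(m)$, given samples of the backgrounds.
\end{claim}

To draw from $\pi_v$, choose a scale $l$ and a token $a=(v,j)$ of that scale with probability $2^{-(j-l)-1}$. These probabilities sum to at most one by~\eqref{eq:token}. Start from $T=\{a\}$ and repeat the following. With probability $1/2$, output $T$. Otherwise draw $U$ from $Q_T$, abort if $U$ meets $T$, and replace $T$ by $T\cup U$. A run that outputs a small piece uses only small pieces and steps with $c(U)<\ln m$. This gives (ii).

For (i) and $T\subseteq R$, let $\Gamma(T)$ be the sum, over the pieces $T'\supseteq T$ closed in $R$, of $e^{6c(T'\setminus T)}$ times the probability that the process started at $T$ outputs $T'$. We show $\Gamma(T)\ge1/2$ by downward induction on $T$. If $T$ is closed, as $R$ itself is, the term $T'=T$ suffices. Otherwise the claim gives
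\[
\Gamma(T)\ge\frac12\sum_{U\subseteq R\setminus T}Q_T(U)e^{6c(U)}\,\Gamma(T\cup U)\ge\frac{e^{12}}4 .
\]
So if $a\in R$ is a token of $v$ of depth $d$, the sum in (i) is at least $2^{-d-2}e^{6c_a}\ge1$.
\end{proof}

\paragraph{The algorithm.} Let $\sigma=18n/m$. We change only the weights in a set $I$ of indices with $\tau_i\le\sigma$. For a piece $T$ of scale $l$, let
\[
\bm x(T)=\frac{(u_i(T))_{i\in I}}{\sqrt{\sigma4^l\,(\|\bm u(T)\|_1+4^l)}} .
\]
By~\eqref{eq:flat}, $\|\bm x(T)\|_2\le1$.

\begin{algorithm}[ht]
\caption{One sparsification step}\label{alg:step}
\begin{algorithmic}[1]
\Require Normalized monotone submodular functions $f_1,\dots,f_m$
\State Estimate each $\tau_i$ within $n/m$. Let $I$ be the set of indices with estimate at most $17n/m$.
\For{$v\in E$}
\State Draw $m^{15}$ times from $\pi_v$ restricted to small pieces. Let $\mc S_v$ be the multiset of outputs.
\State For $T\in\mc S_v$, compute $\hat{\bm x}(T)$ in the unit ball with $\|\hat{\bm x}(T)-\bm x(T)\|_2\le1/m$.
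\State $\mc K_v\gets\big\{\bm y\in\bbR^I:\ m^{-15}\sum_{T\in\mc S_v}\exp(\ip{\bm y,\hat{\bm x}(T)}^2/8)\le3\big\}$
\EndFor
\State Draw a standard Gaussian $\bm z\in\bbR^I$. Let $\bm s$ be the point of $[-1,1]^I\cap\bigcap_v\mc K_v$ nearest to $\bm z$.
\State \Return whichever of $\pm\bm s$ has more entries equal to $-1$, extended by zeros outside $I$.
\end{algorithmic}
\end{algorithm}

We assume for now that the estimates in Algorithm~\ref{alg:step} are correct, and discuss them below. Call a piece $T$ \emph{bad} if $|\ip{\bm s,\bm x(T)}|>10\sqrt{c(T)}$.

\begin{lemma}\label{lem:bad}
With probability $1-O(1/m)$, every $v$ satisfies $\sum_{T\text{ bad}}\pi_v(T)e^{6c(T)}<1$.
\end{lemma}
\begin{proof}
\emph{Large pieces.} Condition on everything except $\bm z$. Projection onto a closed symmetric convex set is odd and $1$-Lipschitz, so a piece $T$ is bad with probability at most $2e^{-50c(T)}$. The expected contribution of the large pieces to the sum is therefore at most $2m^{-44}$. By Markov's inequality it is at most $1/4$ for all $v$, with probability $1-O(1/m)$.

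\emph{Small pieces.} For $\bm y$ in the grid $(m^{-1}\bbZ\cap[-1,1])^I$ and a small piece $T$, let $\phi_{\bm y}(T)=e^{6c(T)}$ if $|\ip{\bm y,\bm x(T)}|>9\sqrt{c(T)}$, and $\phi_{\bm y}(T)=0$ otherwise. Then $0\le\phi_{\bm y}\le m^6$. By Hoeffding's inequality, except with probability $n(2m+1)^me^{-m^3/8}$, all $v$ and $\bm y$ satisfy
\begin{equation}\label{eq:emp}
\sum_{T\text{ small}}\pi_v(T)\phi_{\bm y}(T)\le\frac14+m^{-15}\sum_{T\in\mc S_v}\phi_{\bm y}(T).
\end{equation}
Take $\bm y$ to be a grid point nearest to $\bm s$, so that $|\ip{\bm s-\bm y,\bm x(T)}|\le1$. Then the left side of~\eqref{eq:emp} is at least the contribution of the small bad pieces. If $T\in\mc S_v$ and $\phi_{\bm y}(T)\ne0$, then $|\ip{\bm s,\hat{\bm x}(T)}|\ge9\sqrt{c(T)}-2\ge8\sqrt{c(T)}$. Hence $\phi_{\bm y}(T)\le e^{-24}\exp(\ip{\bm s,\hat{\bm x}(T)}^2/8)$. Since $\bm s\in\mc K_v$, the right side of~\eqref{eq:emp} is at most $1/4+3e^{-24}$.
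\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
By Lemma~\ref{lem:tau}, at least $m/2$ indices have $\tau_i\le16n/m$, so $|I|\ge m/2$. For $\|\hat{\bm x}\|_2\le1$ we have $\E\exp(\ip{\bm z,\hat{\bm x}}^2/8)\le2/\sqrt3$. So each $\mc K_v$ is a closed symmetric convex set of Gaussian measure at least $1/2$. By Theorem~\ref{thm:gci}, their intersection has measure at least $2^{-n}\ge e^{-\kappa|I|}$ when $C_0$ is large. By Theorem~\ref{thm:rot}, with probability $1-e^{-\Omega(m)}$ the output has at least $\kappa m/4$ entries equal to $-1$.

Suppose that the conclusion of Lemma~\ref{lem:bad} holds. Comparing it with Lemma~\ref{lem:pi}(i), we see that every non-empty set of tokens of one scale has a closed piece that is not bad. Removing such pieces one at a time gives a peeling with no bad piece.

Fix $S$, and apply this to each set $R_l$ of Lemma~\ref{lem:decomp}. Write $l(T)$ for the scale of $T$. By Cauchy--Schwarz,
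\[
\sum_{T\in\mc P}|\ip{\bm s,\bm u(T)}|\le10\sqrt\sigma\,\Big(\sum_{T\in\mc P}4^{l(T)}c(T)\Big)^{1/2}\Big(\sum_{T\in\mc P}\big(\|\bm u(T)\|_1+4^{l(T)}\big)\Big)^{1/2}.
\]
By Lemma~\ref{lem:decomp}, the first sum on the right is $O(\log K)F(S)$. The second is $O(F(S))$, because the vectors $\bm u(T)$ are non-negative. Since $\|\bm s\|_\infty\le1$, we conclude that
\[
|\ip{\bm s,\bm f(S)}|\le\big(40\gamma+O(\sqrt{\sigma\log K})\big)F(S),
\]
which is the required bound.

\emph{Polynomial time.} The backgrounds involve infinitely many coins. We implement them by setting the coins of all tokens of depth more than $m$ to zero. Over $\poly(m)$ samples, this changes the execution with probability $2^{-\Omega(m)}$. A sample of the whole chain $(W_l)_l$ then takes $\poly(m)$ submodular minimizations. The chain changes at no more than $n$ scales, so $\sum_l4^{-l}f_i(W_{l+1})$ can be summed in closed form.

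Each $\tau_i$ is the mean of a variable lying between $0$ and $Y$, whose second moment is $O(n^2)$ by Lemma~\ref{lem:tau}. For a small piece $T$ of scale $l$, \eqref{eq:token} gives
\begin{equation}\label{eq:range}
\alpha(T)\le4^le^{c(T)}\le m4^l.
\end{equation}
So $\bm u(T)$ is the mean of a vector of $\ell_1$ norm at most $m4^l$, while the denominator of $\bm x(T)$ is at least $\sqrt\sigma\,4^l$. Thus $\poly(m)$ samples make all the estimates correct with probability $1-2^{-m}$.

Finally, the projection is an explicit convex program whose feasible set contains the unit ball and lies in the cube. We compute $\bm s$ within $1/m$ in each coordinate by the ellipsoid method~\cite{GLS88}, clip it to the cube, and round the entries within $1/m$ of $\pm1$. This changes $\ip{\bm s,\bm f(S)}$ by at most $2F(S)/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the $f_i$ are normalized. Otherwise subtract $f_i(\emptyset)$ and add a new element whose marginal value for $f_i$ is always $f_i(\emptyset)$.

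We first reduce to $O(n^2/\epsilon^2)$ terms, as in~\cite{KK24}. Ignoring elements with $F(\{v\})=0$, we have $f_i(S)/F(S)\le\sum_vf_i(\{v\})/F(\{v\})$. These upper bounds sum to at most $n$ and take $O(Nn)$ time to compute. Drawing $O(n^2/\epsilon^2)$ terms with probabilities proportional to them gives an $\epsilon/4$-sparsifier with probability at least $1-1/(20n)$, by the Chernoff and union bounds of~\cite{RY22}.

Let $m_*=Cn\epsilon^{-2}\log(2/\epsilon)$ for a large constant $C$. While the number $m$ of remaining terms exceeds $m_*$, apply Theorem~\ref{thm:step}, multiply each $f_i$ by $1+s_i$, and remove the terms of weight zero. The values of $m$ decrease geometrically. So the relative errors sum to $O(\sqrt{(n/m_*)\log(m_*/n)})\le\epsilon/4$, and the failure probabilities sum to $O(1/m_*)\le1/(20n)$. Together with the first step, the compounded error is at most $\epsilon$.
\end{proof}

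\section{Applications and extensions}
\subsection{Maximization under constraints}
The sparsifier is accurate on all sets, so a $\rho$-approximate maximizer of $F'$ under any constraint is a $(1-2\epsilon)\rho$-approximate maximizer of $F$. The constraint may be chosen after the sparsifier is built. For fixed $\epsilon$, every instance of \textsc{Max Coverage} or \textsc{Facility Location} with $n$ sets or facilities thus reduces in polynomial time to one with $O(n)$ weighted points or clients.

\subsection{Submodular hypergraphs}
A submodular hypergraph is a family of submodular functions $f_i\ge0$ with $f_i(\emptyset)=f_i(E)=0$. Cut functions of directed and undirected hyperedges are examples. Let $\deg(v)=F(\{v\})+F(E\setminus\{v\})$.

\begin{corollary}\label{cor:additive}
For every submodular hypergraph, a randomized polynomial-time algorithm finds a reweighting $F'$ with $O(n\epsilon^{-2}\log(2/\epsilon))$ terms such that $|F'(S)-F(S)|\le\epsilon\sum_{v\in S}\deg(v)$ for all $S$.
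\end{corollary}
\begin{proof}
Let $q_i(S)=\sum_{v\in S}f_i(E\setminus\{v\})$. Every marginal value of $v$ under $f_i$ is at least $-f_i(E\setminus\{v\})$, so both $q_i$ and $f_i+q_i$ are monotone and submodular. Apply Theorem~\ref{thm:main}, with error $\epsilon/2$, to the functions $(S,S')\mapsto(f_i+q_i)(S)+q_i(S')$ on two disjoint copies of $E$. Subtracting the guarantees at $(S,\emptyset)$ and $(\emptyset,S)$ bounds the error by $\frac\epsilon2(F(S)+2\sum_iq_i(S))\le\epsilon\sum_{v\in S}\deg(v)$.
\end{proof}

\subsection{Submodular function minimization}
To minimize exactly, we keep a modular part of every term and sample only the remainders. The remainders shrink as we restrict to smaller lattices of near-minimizers.

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Fix a minimizer $S^*$ of $F=\sum_if_i$. We maintain a family $\mc L\ni S^*$, closed under union and intersection, and a number $\Delta$ with $F(S)\le F(S^*)+\Delta$ on $\mc L$. We store the least member $P$ of $\mc L$ and, for each $v\in\bigcup\mc L$, the least member $D_v$ containing $v$. Initially $\mc L=2^E$ and $\Delta=2NM$. Each round divides $\Delta$ by $\beta$. Once $\Delta<1$, the set $P$ is a minimizer.

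\emph{Sampling.} Evaluate every $f_i$ on a maximal chain of $\mc L$ and on the sets $D_v$. Each member of $\mc L$ is a union of $P$ and differences of consecutive chain sets. So there is a unique modular function $y_i$ on $\mc L$ that agrees with $f_i$ on the chain. By submodularity, $g_i=f_i-y_i$ is non-negative on $\mc L$. It is therefore subadditive, and $g_i\le\rho_i:=\sum_vg_i(D_v)$ on $\mc L$. The increments of $F$ along the chain are at most $\Delta$ in absolute value. Hence $\sum_ig_i\le(n+1)\Delta$ on $\mc L$, and $\rho:=\sum_i\rho_i\le2n^2\Delta$.

Let $\zeta=\Delta/(10n^2\beta)$. Draw $t=O(\beta^2n^8(n+\log r))$ indices $i_1,\dots,i_t$ independently with probabilities $\rho_i/\rho$, and set
\[
\widetilde F=\sum_iy_i+\frac\rho t\sum_{k=1}^t\frac{g_{i_k}}{\rho_{i_k}}.
\]
If $\rho=0$, omit the second sum. By Hoeffding's inequality and a union bound, $|\widetilde F-F|\le\zeta$ on $\mc L$ with probability at least $1-1/(10r)$. The function $G(S)=\widetilde F(S)+3\zeta|S|$ is submodular on $\mc L$ and takes $t$ queries to evaluate.

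\emph{Shrinking the lattice.} Let $P'$ be the least minimizer of $G$ on $\mc L$, and $D'_v$ its least minimizer among the members containing $v$. By submodularity, $P'\subseteq D'_v$, and $u\in D'_v$ implies $D'_u\subseteq D'_v$ and $G(D'_u)\le G(D'_v)$. Let $V'=\{v:G(D'_v)\le G(P')+5n\zeta\}$. The unions of $P'$ with sets $D'_v$, $v\in V'$, then form a lattice $\mc L'$.

Let $Z=P'$, or $Z=D'_v$ with $v\in S^*$. Since $G(Z\cap S^*)\ge G(Z)$, submodularity gives $G(Z\cup S^*)\le G(S^*)$. Every proper superset of $S^*$ in $\mc L$ has $G$-value at least $G(S^*)+\zeta$, so $Z\subseteq S^*$. Also $G(D'_v)\le G(S^*)\le G(P')+(3n+2)\zeta$ for $v\in S^*$. Hence $S^*\in\mc L'$.

The function $G-G(P')$ is non-negative and submodular on $\mc L$, and so it is at most $5n^2\zeta$ on $\mc L'$ by subadditivity. Since $G(P')\le G(S^*)$, every $S\in\mc L'$ has $F(S)-F(S^*)\le(5n^2+3n+2)\zeta\le\Delta/\beta$. This completes the round. The bound $O(Nn)$ follows by taking $\beta=2N^{1/4}$.

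\emph{Lower bound.} On $E=\{1,\dots,n\}$, let $f_0(S)$ count the pairs $u<v$ with $v\in S$ and $u\notin S$. It vanishes exactly on the $n+1$ initial segments. All its mixed second differences equal $-1$, so it stays submodular if one value is lowered by one. Take $N$ copies of $f_0$, and lower a random copy at a random initial segment. That segment is the unique minimizer of the sum. Consider a deterministic algorithm with $q$ queries, and its run when all answers are those of $f_0$. It can succeed only if this run queries the chosen copy at the chosen segment, or outputs that segment. This has probability at most $q/(N(n+1))+1/(n+1)$. Yao's principle gives $q=\Omega(Nn)$.
\end{proof}

\section*{Conclusion}
Sums of monotone submodular functions have sparsifiers of linear size that can be found in polynomial time from value oracles. Two limitations remain: the size exceeds the lower bound by a factor $\log(2/\epsilon)$, and the polynomials in the running times have large degree. Our decomposition uses monotonicity in an essential way, and we leave open whether the multiplicative guarantee of Theorem~\ref{thm:main} extends to all symmetric submodular functions in polynomial time.

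\section{Missing proofs}
\subsection{Proof of Claim~\ref{claim:grow}}\label{sec:claim}
Fix a piece $T$ of scale $l$. Write $h=h_T$, $X=X_l$, $\zeta=\gamma4^l$ and $R'=R\setminus T$. We are given that $\E h(X)-\E h(R'^\circ)>\zeta$.

\paragraph{A Fourier inequality.} Identify token sets with $0/1$ vectors. Let $P_a=\eta_a^8$, and let $\chi_a(x)=(x_a-P_a)/\sqrt{P_a(1-P_a)}$. The products $\chi_U=\prod_{a\in U}\chi_a$ form an orthonormal basis for the law of $X$. Let $\varphi=\sum_U\hat\varphi(U)\chi_U$ be the indicator of a family $\mc D$ that is closed under taking subsets, and let $\mu=\bbP[X\in\mc D]$. We show that
\begin{equation}\label{eq:downset}
\mu^2\le\bbP[R'^\circ\in\mc D]\cdot\sum_{U\subseteq R'}e^{c(U)}\hat\varphi(U)^2.
\end{equation}
For $a\in R'$, let $\chi'_a$ be the function of $x_a$ that agrees with $\chi_a$ at $x_a=1$ and has mean zero under the law of $R'^\circ$. Its second moment is $\frac{1-P_a}{P_a}\cdot\frac{1-\eta_a}{\eta_a}\le e^{c_a}$. On subsets of $R'$ define
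\[
\psi=\sum_{U\subseteq R'}\hat\varphi(U)\prod_{a\in U}\chi'_a.
\]
Then $\E\psi(R'^\circ)=\mu$, and by orthogonality $\E\psi(R'^\circ)^2$ is at most the sum in~\eqref{eq:downset}.

The function $\psi$ arises from $\varphi$ by averaging out the coordinates outside $R'$ and applying the linear map $1\mapsto1$, $\chi_a\mapsto\chi_a'$ in each coordinate $a\in R'$. That map does not change the value at $x_a=1$. So $\psi(x)$ is a linear combination of values $\varphi(y)$ with $y\supseteq x$, and it vanishes when $x\notin\mc D$. Cauchy--Schwarz now gives~\eqref{eq:downset}.

By the AM--GM inequality, the two factors on the right of~\eqref{eq:downset} add up to at least $2\mu$. Since $\mu=\sum_U\hat\varphi(U)^2$, it follows that
\[
\mu-\bbP[R'^\circ\in\mc D]\le\sum_{\emptyset\ne U\subseteq R'}e^{c(U)}\hat\varphi(U)^2-\sum_{U\ne\emptyset}\hat\varphi(U)^2 .
\]
Apply this to the indicator $\varphi_t$ of $\{h>t\}$, integrate over $t\ge0$, and average over the backgrounds. With
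\[
\omega(U)=\E\int_0^\infty\hat\varphi_t(U)^2\,dt,\qquad\Lambda=\zeta+\sum_{U\ne\emptyset}\omega(U),\qquad\nu(U)=\frac{\omega(U)}\Lambda\quad(U\ne\emptyset),
\]
we obtain a sub-distribution $\nu$ on non-empty sets that does not depend on $R$ and satisfies
\begin{equation}\label{eq:nu}
\sum_{U\subseteq R'}\nu(U)e^{c(U)}\ge1.
\end{equation}
If $T$ is large, we take $Q_T=\nu$. From now on $T$ is small. We do not know how to sample from $\nu$, so we replace it by $Q_T=(Q^1+Q^2)/2$. The part $Q^1$ will be efficiently samplable, and $Q^2$ will be supported on sets with $c(U)\ge\ln m$.

\paragraph{The part $Q^1$.} For $V\ne\emptyset$, let $\nu'(V)=\sum_{U\supseteq V}2^{-|U|}\nu(U)$. Call $V$ \emph{heavy} if $\nu'(V)\ge\rho:=m^{-5}/4$. We give a polynomial-time procedure whose output law $Q^1$ satisfies $Q^1(V)\ge\nu'(V)/4$ for every heavy $V$.

Order the $O(n^2)$ tokens of scale $l$. Let $B_k$ be a uniformly random subset of the first $k$ tokens, and let
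\[
\omega_k(V)=\sum_U\omega(U)\,\bbP[U\cap B_k=V].
\]
Let $X'$ be obtained from $X$ by resampling the coordinates in $B_k$. By Parseval's identity and $\int_0^\infty\varphi_t(X)\varphi_t(X')\,dt=\min\{h(X),h(X')\}$,
\[
\omega_k(V)=\E\big[\bm1\{V\subseteq B_k\}\,\min\{h(X),h(X')\}\,\chi_V(X)\chi_V(X')\big].
\]
By~\eqref{eq:range}, $h\le H:=m4^l\le m^2\zeta$. When $V\subseteq B_k$, the variables $\chi_V(X)$ and $\chi_V(X')$ are independent, so the variable in brackets has second moment at most $H^2$. Hence $\omega_k(V)$ can be estimated within $\rho\zeta/100$ in polynomial time.

For $k=1,2,\dots$, extend each retained set by including or excluding the $k$-th token, starting from the empty set. Retain the sets whose estimate of $\omega_k$ is at least $\rho\zeta/2$. Since $\sum_V\omega_k(V)\le H$, correct estimates leave at most $3H/(\rho\zeta)$ sets at each stage; we abort if there are more. At the end, output a non-empty retained set with probability proportional to its estimate.

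With polynomially many samples, all estimates are correct with probability at least $1/2$. Suppose they are. At the last stage $\omega_k(V)=\Lambda\nu'(V)$ for $V\ne\emptyset$, and the weight of each prefix of $V$ is at least this large. So every heavy $V$ is retained. The final estimates have relative error below $3\%$, and the true weights of the non-empty sets sum to at most $\Lambda$. So a heavy $V$ is output with probability at least $\nu'(V)/2$. This proves the bound on $Q^1$.

\paragraph{The part $Q^2$.} Start from $Z=\emptyset$. While $c(Z)<\ln m$, draw $U$ from $\nu$, abort if $U\subseteq Z$, and replace $Z$ by $Z\cup U$. Let $Q^2$ be the law of the final set. This process is never run by the algorithm.

\paragraph{One of the two parts succeeds.} Call $U$ \emph{anchored} if it has a heavy subset $V$ with $c(V)\ge c(U)/2$.

Suppose first that the anchored sets contribute at least $1/2$ to~\eqref{eq:nu}. Since $2^{|U|}\le e^{c(U)}$,
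\[
\sum_{V\subseteq R'\text{ heavy}}\nu'(V)e^{4c(V)}\ge\sum_{U\subseteq R'\text{ anchored}}2^{-|U|}\nu(U)e^{2c(U)}\ge\frac12 .
\]
Hence $\sum_{V\subseteq R'}Q_T(V)e^{5c(V)}\ge e^{12}/16\ge1$.

Otherwise the sets that are not anchored contribute at least $1/2$. Let $Z\subseteq R'$ have $c(Z)<\ln m$. If $U$ is not anchored and $c(U\cap Z)\ge c(U)/2$, then $U\cap Z$ is non-empty and not heavy, and $2^{|U|}\le e^{c(U)}\le m^2$. There are at most $m$ subsets of $Z$, so all such $U$ together contribute at most $m\cdot m^2\cdot m^2\rho=1/4$ to~\eqref{eq:nu}. Thus the sets with $c(U\setminus Z)>c(U)/2$ contribute at least $1/4$, and
\[
\sum_{U\subseteq R',\ U\not\subseteq Z}\nu(U)\,e^{3c(U\setminus Z)}\ge\frac{e^{12}}4\ge1 .
\]
This holds at every state $Z\subseteq R'$ at which the process continues. Downward induction on $Z$, as in Lemma~\ref{lem:pi}, gives $\sum_{Z\subseteq R'}Q^2(Z)e^{3c(Z)}\ge1$. Hence $\sum_{Z\subseteq R'}Q_T(Z)e^{5c(Z)}\ge1$ in this case too. \qed

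\subsection{Proof of Remark~\ref{rem:tight}}\label{sec:tight}
Let $d=\lfloor(40\epsilon)^{-2}\rfloor$. Take $\lfloor n/(2d)\rfloor$ disjoint copies of $K_{d,d}$, with a term $f_e(S)=\min\{1,|e\cap S|\}$ for each edge $e$. Given an $\epsilon$-sparsifier, let $D$ be the $d\times d$ matrix of the numbers $w_e-1$ on one copy. For sets $X$ and $Y$ on its two sides, $F(X)+F(Y)-F(X\cup Y)$ counts the edges between them. So the entries of $D$ on $X\times Y$ sum to at most $3\epsilon d^2$ in absolute value, and $\bm x^\top D\bm y\le12\epsilon d^2$ for all sign vectors $\bm x,\bm y$.

If half of the edges of the copy have weight zero, then the Euclidean norms of the rows of $D$ sum to at least $d^{3/2}/2$. Khintchine's inequality then gives sign vectors with $\bm x^\top D\bm y\ge d^{3/2}/(2\sqrt2)>12\epsilon d^2$, a contradiction. So the sparsifier has $\Omega(nd)=\Omega(n/\epsilon^2)$ terms. \qed

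\begin{thebibliography}{99}\small
\bibitem{ACK16} A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. Woodruff, Q. Zhang. On sketching quadratic forms. ITCS 2016.
\bibitem{BCCHZ26} Z. Bao, D. Cai, X. Chen, Y. He, C. Zhang. Nearly optimal submodular sparsification, with and without cardinality constraints. arXiv:2606.20777.
\bibitem{BSS12} J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput. 41, 2012.
\bibitem{BL06} Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. Combinatorica 26, 2006.
\bibitem{DJLPY22} S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. NeurIPS 2022.
\bibitem{FW26} X. Fang, T. Wang. A note on a result of Chen Li: the thinning problem via the kernel method. arXiv:2609.18458.
\bibitem{Fuj80} S. Fujishige. Lexicographically optimal base of a polymatroid with respect to a weight vector. Math. Oper. Res. 5, 1980.
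\bibitem{GL89} O. Goldreich, L. Levin. A hard-core predicate for all one-way functions. STOC 1989.
\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{JLLS23} A. Jambulapati, J. R. Lee, Y. P. Liu, A. Sidford. Sparsifying sums of norms. FOCS 2023.
\bibitem{KK24} Y. Kenneth, R. Krauthgamer. Cut sparsification and succinct representation of submodular hypergraphs. ICALP 2024.
\bibitem{KPS24} S. Khanna, A. Putterman, M. Sudan. Almost-tight bounds on preserving cuts in classes of submodular hypergraphs. ICALP 2024.
\bibitem{KZ23} J. Kudla, S. \v{Z}ivn\'y. Sparsification of monotone $k$-submodular functions of low curvature. arXiv:2302.03143.
\bibitem{KM93} E. Kushilevitz, Y. Mansour. Learning decision trees using the Fourier spectrum. SIAM J. Comput. 22, 1993.
\bibitem{LSW15} Y. T. Lee, A. Sidford, S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015.
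\bibitem{LR99} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46, 1999.
\bibitem{Li26} C. Li. On $p$-spread measures. arXiv:2609.08967.
\bibitem{Qua24} K. Quanrud. Quotient sparsification for submodular functions. SODA 2024.
\bibitem{RY22} A. Rafiey, Y. Yoshida. Sparsification of decomposable submodular functions. AAAI 2022. arXiv:2201.07289.
\bibitem{RR20} V. Reis, T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. SODA 2020.
\bibitem{RR26} V. Reis, T. Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147.
\bibitem{Rot17} T. Rothvoss. Constructive discrepancy minimization for convex sets. SIAM J. Comput. 46, 2017.
\bibitem{Roy14} T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. Far East J. Theor. Stat. 48, 2014.
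\end{thebibliography}
\end{document}
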